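\documentclass[12pt]{amsart}

\usepackage{amsfonts, amssymb, amsmath, mathtools}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\ch}{{\mathsf c}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\demph}[1]{{\sl #1}}

\title{Rigid Flat Bands for Periodic Magnetic Operators in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

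\subjclass[2020]{35P05, 35J10, 81Q10, 81V70.}
\keywords{Flat Bands, Landau Levels, Chern Number, Laplace Transformations, Absolute Continuity.}

\begin{document}

\begin{abstract}
We consider Schr\"odinger operators on $\mathbb R^2$ whose metric, magnetic field and potential are smooth and periodic, with rational flux. We prove that such an operator has a flat band with nonzero Chern number if and only if its sequence of Laplace transformations terminates. This is an explicit differential equation for the coefficients. When the flux through a cell is less than $4\pi$ there are no other flat bands, so we obtain a necessary and sufficient condition for absolutely continuous spectrum.
\end{abstract}

\maketitle

\section{Introduction and main result}

A flat band of a periodic operator is an energy that lies in the spectrum of every Floquet fiber. It is the only obstruction to purely absolutely continuous spectrum. The oldest examples are the Landau levels. Flat bands with nonzero Chern number are of particular interest in physics, because they can host fractional quantum Hall states. Those of the chiral model of twisted bilayer graphene are built from theta functions, as the lowest Landau level is \cite{TKV}, and Landau levels are now a standard template for flat bands in moir\'e materials \cite{LMFOW}.

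In this paper, we ask exactly which periodic Schr\"odinger operators in the plane have a flat band, and whether the Landau level template is forced.

Flat bands are known to be exceptional. Faust and Liu \cite{FL} proved that a connected periodic graph has none for generic weights and potentials, and Faust and Kachkovskiy \cite{FK} showed that it is enough to vary the potential. Fu and Huang \cite{FH} obtained a generic result for elliptic operators in divergence form. These theorems do not describe the exceptional operators. In the plane, there are no exceptions when the magnetic flux through a cell is zero \cite{Th,BS,SS}, in agreement with \cite[Conjecture 5.18]{Ku}.

For nonzero flux the situation is different. The zero modes of the Pauli operator form a flat band for every periodic field \cite{AC,DN}. Novikov and Veselov \cite{NV} produced further flat bands from these by Laplace transformations. In the other direction, Klopp \cite{Kl} proved that a constant field with rational flux and a generic periodic potential gives absolutely continuous spectrum. The closest work to ours is that of Danilov, also for a constant field. For flux $2\pi/q$ with $q$ an integer, he showed that an eigenvalue must be a Landau level shifted by the mean of the potential, and that the potential must then be smooth \cite{Da1}. He also constructed nonconstant smooth potentials for which a higher Landau level survives \cite{Da2}. To our knowledge, no necessary and sufficient condition for a flat band was known for any nonzero flux.

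We prove that the construction of Novikov and Veselov, once its intermediate steps are allowed to be singular, accounts for every flat band with nonzero Chern number.

\begin{Theorem}\label{Thm:intro}
Let $H$ be a Schr\"odinger operator on $\RR^2$ with smooth periodic metric, magnetic field and potential. Let its flux through a cell be $2\pi\alpha$, with $\alpha>0$ rational. Every flat band of $H$, at an energy $\lambda$, is of one of the following two kinds.
\begin{enumerate}
\item The Laplace sequence of $H-\lambda$ terminates. The band has Chern number $1$ and $\alpha$ states per cell, as a Landau level does.
\item The band has Chern number $0$, and its number of states per cell is an integer that is at most $\alpha/2$.
\end{enumerate}
Conversely, termination always produces a flat band. In particular, if $\alpha<2$, then $\lambda$ is an eigenvalue of $H$ if and only if the Laplace sequence of $H-\lambda$ terminates.
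\end{Theorem}

The precise statement is Theorem~\ref{Thm:Main}. It requires no smallness, no genericity, and no spectral gap around the band.

For lattice operators with finite range hopping, flat bands with nonzero Chern number do not exist \cite{CMST}. Theorem~\ref{Thm:intro} is a continuum counterpart of that result: such bands exist, but only for exactly solvable operators. For example, if the field and the metric are real analytic, then the potential must be real analytic too (Corollary~\ref{Cor:Main}).

Some regularity is needed. For point interactions on a lattice and $\alpha>1$, the states of the lowest Landau level that vanish on the lattice form a flat band with $\alpha-1$ states per cell; see \cite{DMP}. We leave two questions open. We do not treat irrational flux, and we do not decide whether the second alternative actually occurs for some $\alpha\geq 2$.

As in the method of Thomas \cite{Th}, the proof uses large complex quasimomenta. Here the fiber operator never becomes invertible for reasons of size, so we study how its kernel grows instead. The steps are as follows.

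\begin{itemize}
\item[Step 1] At large complex quasimomentum, we reduce the operator to a square matrix acting on the lowest Landau level. This matrix decays faster than any power. See Section~\ref{Sec:Reduction}.
\item[Step 2] We identify the Laplace invariants with Wronskians of a formal Bloch solution. See Section~\ref{Sec:Wronskian}.
\item[Step 3] We show that the matrix vanishes identically if and only if the Laplace sequence terminates. See Section~\ref{Sec:Maximal}.
\item[Step 4] If the matrix is singular but not zero, we bound the growth of its kernel from below by a curvature computation, and from above by Jensen's formula. The two bounds are compatible only for Chern number $0$. See Section~\ref{Sec:Growth}.
\item[Step 5] We use magnetic translations to show that the number of states per cell is then an integer. See Section~\ref{Sec:Result}.
\end{itemize}

\section{Background and Main Results}\label{Sec:MainRes}

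\subsection{Periodic Magnetic Operators}
Identify $\RR^2$ with $\CC$ by $z=x_1+ix_2$, and write $\partial=\partial_z$ and $\dbar=\partial_{\bar z}$. Let $\Lambda=\ZZ e_1+\ZZ e_2$ be a lattice with cell $\Omega$. Let $B$, $V$ and $\rho>0$ be smooth, real, $\Lambda$-periodic functions. Choose a smooth real $A$ with $\partial_1A_2-\partial_2A_1=B$, put $\nabla_j=\partial_j-iA_j$, and consider
\begin{equation}\label{eq:H}
H=-\rho^{-1}(\nabla_1^2+\nabla_2^2)+V\quad\text{on } L^2(\RR^2,\rho\,dx).
\end{equation}
By uniformization of the torus, an operator with an arbitrary smooth periodic metric takes this form in suitable coordinates. We assume that
\[
\alpha:=\frac1{2\pi}\int_\Omega B\,dx=\frac Nq,\qquad N,q\ \text{coprime positive integers}.
\]
Negative flux reduces to this case by complex conjugation.

Fix $\lambda\in\RR$ and set
\[
\nabla_z=\tfrac12(\nabla_1-i\nabla_2),\qquad \nabla_{\bar z}=\tfrac12(\nabla_1+i\nabla_2),
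\]
\[
b=\tfrac12B,\qquad W=\tfrac14\big(B+\rho(V-\lambda)\big).
\]
Then $[\nabla_z,\nabla_{\bar z}]=b$, and the equation $Hu=\lambda u$ becomes
\begin{equation}\label{eq:main}
\nabla_z\nabla_{\bar z}u=Wu.
\end{equation}

\subsection{Floquet Theory}\label{Sec:Floquet}
The magnetic translations $U_1,U_2$ are the translations by $e_1,e_2$, multiplied by phases so that they commute with $\nabla_1$ and $\nabla_2$. They satisfy $U_2U_1=\omega U_1U_2$ with $\omega=e^{\pm2\pi i\alpha}$. Hence $U_1^q$ and $U_2$ commute.

For $w\in X:=(\CC^*)^2$, let $\calK(w)$ be the space of solutions of \eqref{eq:main} on $\RR^2$ with
\[
U_1^qu=w_1u,\qquad U_2u=w_2u.
\]
It is the kernel of a holomorphic family of Fredholm operators. Its dimension therefore takes its minimal value $r$ outside a proper analytic subset of $X$. By Floquet theory, $H$ has no singular continuous spectrum, and $\lambda$ is an eigenvalue if and only if $r\geq1$; see \cite[Section 6]{Ku} and \cite{Kl}.

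\begin{Definition}
If $r\geq1$, we say that $H$ has a \demph{flat band} at $\lambda$. Its \demph{density}, the number of states per cell $\Omega$, is $\beta:=r/q$. \hfill$\diamond$
\end{Definition}

Near any point of $X$, the Fredholm family reduces to a holomorphic square matrix. Take a basis of its kernel over the field of meromorphic germs, form the exterior product, and remove denominators and common factors. This gives a holomorphic $r$-vector $s(w)$ that spans $\bigwedge^r\calK(w)$ for generic $w$. It is unique up to a nonvanishing holomorphic factor, and its zeros are isolated because $\dim X=2$. These local generators define a holomorphic line bundle $\det\calK$ on $X$.

\begin{Definition}
The \demph{Chern number} $\ch$ of the flat band is the class of $\det\calK$ in $H^2(X,\ZZ)\cong\ZZ$. The sign is chosen so that the lowest Landau level has $\ch=1$. \hfill$\diamond$
\end{Definition}

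If the flat band is isolated from the rest of the spectrum, $\ch$ is the usual Chern number of the Bloch bundle over $|w_1|=|w_2|=1$.

\subsection{The Laplace Sequence}
Consider the recursion
\begin{equation}\label{eq:toda}
\tau_{-1}=\tau_0=1,\qquad
\tau_{n+1}\tau_{n-1}=(W+nb)\tau_n^2-\tau_n\,\partial\dbar\tau_n+|\partial\tau_n|^2 .
\end{equation}
To avoid dividing by zero, first replace $W$ by $W+t$ with $t$ large and positive. By induction, $\tau_{n+1}\tau_{n-1}/\tau_n^2=t+O(1)$ in $C^\infty$, so each $\tau_n$ is defined for large $t$. Theorem~\ref{Thm:Wronskian} shows that $\tau_n$ is a polynomial in $t$ with smooth coefficients. From now on $\tau_n$ denotes its value at $t=0$. These functions are smooth, real and $\Lambda$-periodic, and they satisfy \eqref{eq:toda}. The first two are
\[
\tau_1=W,\qquad \tau_2=(W+b)W^2-W\partial\dbar W+|\partial W|^2 .
\]

\begin{Definition}
The \demph{Laplace sequence} of $H-\lambda$ \demph{terminates at step $m$} if $m\geq 0$ is the least integer with $\tau_{m+1}\equiv0$. \hfill$\diamond$
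\end{Definition}

Where $\tau_1,\dots,\tau_n$ do not vanish, we have the classical \demph{Laplace invariants}
\begin{equation}\label{eq:Wn}
W_n:=\frac{\tau_{n+1}\tau_{n-1}}{\tau_n^2}=W+nb-\partial\dbar\log|\tau_n| .
\end{equation}
The Laplace transformation $u\mapsto\nabla_{\bar z}u$ turns \eqref{eq:main} into an equation of the same type with $W_1$ in place of $W=W_0$, and so on. Termination means that this process reaches a Pauli operator at energy zero.

\begin{Example}
Let $B$ be constant and $\rho=1$. If $V=0$, then $4W_n=(2n+1)B-\lambda$, so the sequence terminates exactly at the Landau levels.

Now let $h(x_1)$ be a nonconstant periodic solution of $h''=2B-4e^h$, and put $V=\lambda-B-4e^h$. Then $W=-e^h$ and $W_1=0$, so the sequence terminates at step $1$. The eigenfunctions are $W^{-1}\nabla_z(Wf)$ with $\nabla_{\bar z}f=0$. \hfill$\diamond$
\end{Example}

\subsection{Precise Formulation of the Main Result}

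\begin{Theorem}\label{Thm:Main}
Let $H$ be as in \eqref{eq:H}, with $\alpha>0$ rational, and let $\lambda\in\RR$.
\begin{enumerate}
\item Suppose that the Laplace sequence of $H-\lambda$ terminates at step $m$. Then $H$ has a flat band at $\lambda$, with $\beta=\alpha$ and $\ch=1$. The function $\tau_m$ has finitely many zeros modulo $\Lambda$, of even orders $2\nu_i$, and
\begin{equation}\label{eq:energy}
\frac1{2\pi}\int_\Omega(\lambda-V)\rho\,dx=(2m+1)\alpha+2\sum_i\nu_i .
\end{equation}
\item Suppose that the sequence does not terminate and that $H$ has a flat band at $\lambda$. Then $\ch=0$, and $\beta$ is an integer with $1\leq\beta\leq\alpha/2$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{Cor:Main}
Let $\alpha>0$ be rational.
\begin{enumerate}
\item If $\alpha<2$, then the spectrum of $H$ is purely absolutely continuous if and only if $\tau_n\not\equiv0$ for all $n\geq1$ and all $\lambda\in\RR$.
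\item Let $B$ and $\rho$ be real analytic. Suppose that $H$ has a flat band with $\ch\neq0$, or that $\alpha<2$ and $H$ has an eigenvalue. Then $V$ is real analytic.
\end{enumerate}
\end{Corollary}

\section{The Lowest Landau Level and Notation}\label{Sec:Basics}

\subsection{Normal Form}
Let $b_0>0$ be the mean of $b$. Choose a smooth periodic $\sigma>0$ with $\partial\dbar\log\sigma=b_0-b$. The operators
\[
\nabla^0_{\bar z}=\sigma^{-1/2}\nabla_{\bar z}\sigma^{1/2},\qquad
\nabla^0_z=\sigma^{1/2}\nabla_z\sigma^{-1/2}
\]
form a unitary connection with constant curvature, $[\nabla^0_z,\nabla^0_{\bar z}]=b_0$.

Let $\TT=\CC/(\ZZ qe_1+\ZZ e_2)$. The functions fixed by $U_1^q$ and $U_2$ are the sections of a Hermitian line bundle of degree $N$ over $\TT$. Let $\calH$ be the space of its $L^2$ sections with respect to Lebesgue measure, and let $\calH^1,\calH^2$ be the Sobolev spaces. For $\kappa\in\CC$, put
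\[
D_\kappa=\nabla^0_{\bar z}+\kappa,\qquad D_\kappa^*=-\nabla^0_z+\bar\kappa .
\]
For a section $u$, the function $\sigma^{1/2}e^{\kappa\bar z-\bar\eta z}u$ solves \eqref{eq:main} if and only if
\begin{equation}\label{eq:Q}
Q(\kappa,\eta)u:=(D_\eta^*\sigma D_\kappa+\sigma W)u=0 .
\end{equation}
We write $\calK(\kappa,\eta)$ for the kernel of $Q(\kappa,\eta):\calH^2\to\calH$. This operator is holomorphic in $(\kappa,\bar\eta)$, and $Q(\kappa,\eta)^*=Q(\eta,\kappa)$.

The variables $(\kappa,\bar\eta)$ are coordinates on the universal cover of $X$. The deck transformations are $(\kappa,\eta)\mapsto(\kappa+\nu,\eta+\nu)$, where $\nu$ runs over the lattice $\Lambda^*$ for which $e^{\nu\bar z-\bar\nu z}$ is a function on $\TT$. They act on $\calH$ by multiplication by these unimodular functions. The variable
\[
y:=\kappa-\eta
\]
measures the distance from the real quasimomenta.

Put $D=D_\kappa$, $D'=-\sigma^{-1}D_\kappa^*\sigma$ and $\zeta=\bar y$. Then
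\begin{equation}\label{eq:pencil}
Q(\kappa,\eta)=-\sigma\big((D'+\zeta)D-W\big),\qquad [D',D]=b .
\end{equation}

\subsection{The Lowest Landau Level}
We have $D_\kappa D_\kappa^*=D_\kappa^*D_\kappa+b_0$, so
\begin{equation}\label{eq:ladder}
\|D_\kappa^*u\|^2=\|D_\kappa u\|^2+b_0\|u\|^2 .
\end{equation}
By Riemann--Roch, $\calF_\kappa:=\ker D_\kappa$ has dimension $N$. Let $\Pi_\kappa$ be the orthogonal projection onto $\calF_\kappa$, and let $G_\kappa=D_\kappa^*(D_\kappa D_\kappa^*)^{-1}$. Then
\[
D_\kappa G_\kappa=1,\qquad G_\kappa D_\kappa=1-\Pi_\kappa,\qquad \|G_\kappa\|\leq b_0^{-1/2},\qquad \ker G_\kappa^*=\calF_\kappa .
\]
Differentiating $\Pi_\kappa=1-G_\kappa D_\kappa$ gives
\begin{equation}\label{eq:dPi}
\partial_{\bar\kappa}\Pi_\kappa=-\Pi_\kappa(D_\kappa D_\kappa^*)^{-1}D_\kappa .
\end{equation}

Since $\nabla^0$ has constant curvature, a magnetic translation by an arbitrary vector carries $\calF_0$ onto some $\calF_\kappa$. Consequently,
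\begin{equation}\label{eq:basepoint}
\text{for each $x\in\TT$ there are $\kappa$ and $f\in\calF_\kappa$ with $f(x)\neq0$.}
\end{equation}

We recall the curvature formula for a holomorphic family of subspaces of a Hilbert space. Let $u_1,\dots,u_k$ be a holomorphic frame that is orthonormal at a given point. Let $\dot u_i$ be the component of $\partial_\kappa u_i$ orthogonal to the subspace. At that point,
\begin{equation}\label{eq:curv}
\partial_\kappa\partial_{\bar\kappa}\log\|u_1\wedge\dots\wedge u_k\|^2=\sum_i\|\dot u_i\|^2 .
\end{equation}
For $f\in\calF_\kappa$ we have $\dot f=-G_\kappa f$, and $\|G_\kappa f\|^2=\|f\|^2/b_0$. Hence $\det\calF$ has a holomorphic frame $t_0(\kappa)$ on $\CC$ with
\begin{equation}\label{eq:t0}
\|t_0(\kappa)\|^2=e^{\gamma|\kappa|^2},\qquad \gamma:=N/b_0 .
\end{equation}

The area of $\CC/\Lambda^*$ is $\pi^2/|\TT|=\pi/\gamma$. So $\det\calF$ has degree $\pm1$ over this torus, and it generates $H^2(X,\ZZ)$. Holomorphic line bundles on the Stein manifold $X$ are classified by $H^2(X,\ZZ)$. Therefore $\det\calK\cong(\det\calF)^{\otimes\ch}$ holomorphically. The frame $t_0^{\ch}$ corresponds to a generator $s(\kappa,\eta)\in\bigwedge^r\calH$ on all of $\CC^2$. It is holomorphic in $(\kappa,\bar\eta)$, it has isolated zeros, and
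\begin{equation}\label{eq:phi}
\varphi(\kappa,\eta):=\log\|s(\kappa,\eta)\|^2-\ch\gamma|\kappa|^2
\end{equation}
is invariant under the deck transformations. Wherever $s\neq0$, it is the exterior product of $r$ elements of $\calK(\kappa,\eta)$, by continuity.

\subsection{Summary of Notation}
\begin{enumerate}
\item $\alpha=N/q$ is the flux, $r$ is the generic dimension of $\calK$, and $\beta=r/q$.
\item $y=\kappa-\eta$ and $\zeta=\bar y$.
\item $\calF_\kappa$, $\Pi_\kappa$ and $G_\kappa$ are the kernel, kernel projection and right inverse of $D_\kappa$.
\item $T:=G_\kappa(W-D'D)$, an operator on smooth sections.
\item For $f\in\calF_\kappa$, the \demph{formal solution} with leading term $f$ is
\[
\sum_{j\geq0}u_j\zeta^{-j},\qquad u_j:=T^jf .
\]
Since $Du_{j+1}=(W-D'D)u_j$, it solves $(D'+\zeta)Du=Wu$ as a formal series.
\item Constants $C$ are independent of $\kappa$ and $\eta$.
\end{enumerate}

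\section{Large Complex Quasimomenta}\label{Sec:Reduction}

Define
\[
\calG(\kappa,\eta):=\{u\in\calH^2\mid Q(\kappa,\eta)u\in\calF_\eta\},\qquad
\calR:=Q(\kappa,\eta)|_{\calG}:\calG(\kappa,\eta)\to\calF_\eta .
\]
The kernel of $\calR$ is $\calK(\kappa,\eta)$.

\begin{Theorem}\label{Thm:Reduction}
There is $R_0$ such that the following hold for $|y|\geq R_0$.
\begin{enumerate}
\item The map $\Pi_\kappa:\calG(\kappa,\eta)\to\calF_\kappa$ is bijective, and for $u\in\calG(\kappa,\eta)$,
\[
\|D_\kappa u\|+\|u-\Pi_\kappa u\|\leq C|y|^{-1}\|u\|\leq\tfrac12\|u\| .
\]
\item If $u\in\calG(\kappa,\eta)$ and $\Pi_\kappa u=f$, then for every $K$,
\[
\Big\|u-\sum_{j=0}^K\zeta^{-j}T^jf\Big\|\leq C_K|y|^{-K}\|f\| .
\]
\item For every $K$, we have $\|\calR\|\leq C_K|y|^{-K}$.
\end{enumerate}
In particular, $r\leq N$. For fixed $\eta$, both $\calG$ and $\calR$ are holomorphic in $\kappa$.
\end{Theorem}

The proof uses one estimate.

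\begin{Lemma}\label{Lem:small}
For $v\in\calH^1$ and $y\neq0$,
\[
\|G_\eta v\|+\|G_\eta^*v\|\leq C|y|^{-1}(\|v\|+\|D_\kappa v\|).
\]
\end{Lemma}
\begin{proof}
Since $D_\kappa-D_\eta=y$, we have
\[
y\,G_\eta v=G_\eta D_\kappa v-(1-\Pi_\eta)v,\qquad
\bar y\,G_\eta^*v=G_\eta^*D_\kappa^*v-v .
\]
Now use \eqref{eq:ladder}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:Reduction}]
A section $u$ belongs to $\calG$ if and only if $G_\eta^*Qu=0$. Write $u=f+G_\kappa v$, with $f=\Pi_\kappa u$ and $v=D_\kappa u$. Since $G_\eta^*D_\eta^*=1$,
\begin{equation}\label{eq:GQ}
G_\eta^*Qu=\sigma v+G_\eta^*\sigma W(f+G_\kappa v).
\end{equation}
By Lemma~\ref{Lem:small}, the last term has norm at most $C|y|^{-1}(\|f\|+\|v\|)$. So for large $|y|$ and each $f$, there is exactly one $v\in\calH$ for which the right side of \eqref{eq:GQ} vanishes. The equation shows that $v\in\calH^1$, so $u\in\calH^2$. Moreover, every $u\in\calH^2$ satisfies
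\begin{equation}\label{eq:apriori}
\|D_\kappa u\|+\|u-\Pi_\kappa u\|\leq C\big(\|G_\eta^*Qu\|+|y|^{-1}\|\Pi_\kappa u\|\big).
\end{equation}
This proves (1).

For (2) and (3), a deck transformation lets us keep $\kappa$ in a compact set. Let $u^K=\sum_{j\leq K}\zeta^{-j}T^jf$. Then $\Pi_\kappa u^K=f$, and by \eqref{eq:pencil},
\[
Qu^K=\zeta^{-K}\sigma(W-D'D)T^Kf=O(|y|^{-K}\|f\|).
\]
Applying \eqref{eq:apriori} to $u-u^K$ gives (2). Since $\Pi_\eta Q=\Pi_\eta\sigma W$, we have
\[
\calR u=\Pi_\eta\sigma W(u-u^K)+\Pi_\eta Qu^K ,
\]
which gives (3).

Finally, for fixed $\eta$, the space $\calG$ is the kernel of the holomorphic Fredholm family $(1-\Pi_\eta)Q$, and it has constant dimension $N$. Hence it is holomorphic in $\kappa$, and so is $\calR$.
\end{proof}

\section{Laplace Invariants as Wronskians}\label{Sec:Wronskian}

The expression of Laplace invariants through determinants goes back to Darboux \cite{Dar}. We need the following version.

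\begin{Theorem}\label{Thm:Wronskian}
The functions defined by \eqref{eq:toda} with $W+t$ in place of $W$ are polynomials in $t$ with smooth coefficients. For $f\in\calF_\kappa$ and $u_j=T^jf$, the following hold.
\begin{enumerate}
\item For every $n$, we have $\det(D^iu_j)_{0\leq i,j\leq n}=\tau_nf^{n+1}$.
\item Suppose that on an open set $U$, the functions $\tau_1,\dots,\tau_n$ have no zeros and $\tau_{n+1}=0$. Then there is a monic polynomial in $D$ of order $n+1$, with coefficients smooth on $U$, that annihilates every $u_j$ on $U$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We first compute on an open set on which \eqref{eq:toda} holds up to $\tau_{n+1}$, and on which $\tau_1,\dots,\tau_n$ have no zeros. For $0\leq j\leq n$, put
\[
E_j=\tau_j/\tau_{j-1}=W_0\cdots W_{j-1},\qquad
D^{(j)}=E_jDE_j^{-1}=D-\dbar\log|E_j| .
\]
Let $L_0=1$ and $L_{j+1}=D^{(j)}L_j$, so that $L_j$ is monic of order $j$ in $D$. Let $\psi_j=L_ju$, where $u$ is the formal solution. We claim that
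\begin{equation}\label{eq:chain}
(D'+\zeta)\psi_{j+1}=W_j\psi_j,\qquad 0\leq j\leq n .
\end{equation}
For $j=0$ this is the equation for $u$. Assume it for some $j<n$. We have $D^{(j+1)}W_j=W_jD^{(j)}$, and by \eqref{eq:Wn},
\[
[D',D^{(j+1)}]=b-\partial\dbar\log|E_{j+1}|=W_{j+1}-W_j .
\]
Therefore
\[
(D'+\zeta)\psi_{j+2}=D^{(j+1)}W_j\psi_j+(W_{j+1}-W_j)\psi_{j+1}=W_{j+1}\psi_{j+1},
\]
which proves the claim.

Comparing leading terms in \eqref{eq:chain} gives $\psi_j=\zeta^{-j}(E_jf+O(\zeta^{-1}))$. In other words, $L_iu_j=0$ for $j<i$ and $L_iu_i=E_if$. Hence
\begin{equation}\label{eq:triangular}
\det(D^iu_j)_{0\leq i,j\leq n}=\det(L_iu_j)_{0\leq i,j\leq n}=\prod_{i=0}^nE_if=\tau_nf^{n+1}.
\end{equation}

Apply this on all of $\TT$, with $W+t$ in place of $W$ and $t$ large. The left side of \eqref{eq:triangular} is a polynomial in $t$ with smooth coefficients. By \eqref{eq:basepoint}, so is $\tau_n$. Setting $t=0$ gives (1).

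For (2), apply the computation on $U$ with $t=0$. There $W_n=0$, so $(D'+\zeta)\psi_{n+1}=0$. The operator $D'+\zeta$ is injective on formal series in $\zeta^{-1}$. Thus $L_{n+1}u_j=0$ for all $j$.
\end{proof}

\begin{Lemma}\label{Lem:zeros}
Suppose that the Laplace sequence terminates at step $m$. Then $\tau_m$ has finitely many zeros $z_i$ in $\TT$. Near each of them, $\tau_m$ is $|z-z_i|^{2\nu_i}$ times a smooth nonvanishing function, with $\nu_i$ a positive integer. As distributions,
\begin{equation}\label{eq:PL}
\partial\dbar\log|\tau_m|=W+mb+\pi\sum_i\nu_i\delta_{z_i}.
\end{equation}
\end{Lemma}
\begin{proof}
By \eqref{eq:toda}, we have $\partial\dbar\log|\tau_m|=W+mb$ wherever $\tau_m\neq0$. On a disc, choose a smooth real $h$ with $\partial\dbar h=W+mb$. The function $g=\log|\tau_m|-h$ is continuous with values in $[-\infty,\infty)$, and it is harmonic where it is finite. So it is subharmonic or identically $-\infty$. The second case cannot occur on any disc, because $\TT$ is connected and $\tau_m\not\equiv0$.

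At a zero $z_0$ of the smooth function $\tau_m$ we have $g\leq\log|z-z_0|+C$. So the Riesz measure of $g$ has an atom at $z_0$ whose mass is bounded below by an absolute constant. Hence the zeros are isolated, and near each one $g=2\nu\log|z-z_0|+{}$a harmonic function, with $\nu>0$. The sign of $\tau_m$ is constant on a punctured disc. Thus $|z-z_0|^{2\nu}$ is smooth, and $\nu$ is an integer.
\end{proof}

\section{The Case of Maximal Density}\label{Sec:Maximal}

\begin{Theorem}\label{Thm:Maximal}
We have $r=N$ if and only if the Laplace sequence terminates. In this case $\ch=1$.
\end{Theorem}

\begin{Lemma}\label{Lem:rational}
Suppose that $r=N$, and let $f\in\calF_\kappa$. Then the formal solution with leading term $f$ is the Laurent expansion at infinity of a rational function of $\zeta$. In particular, the sections $T^jf$ span a finite-dimensional space.
\end{Lemma}
\begin{proof}
Since $\dim\calK\geq r=N$ everywhere, $\calK=\calG$ for $|y|\geq R_0$. Fix $\kappa$, and regard $Q$ as a function of $\zeta$. For $|\zeta|\geq R_0$, there is a unique $u(\zeta)$ with $Qu(\zeta)=0$ and $\Pi_\kappa u(\zeta)=f$, and it is bounded in $\calH$.

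The operator $(Q,\Pi_\kappa):\calH^2\to\calH\oplus\calF_\kappa$ is Fredholm, and it is injective at $\zeta_0=R_0$. Let $S$ be a bounded left inverse at $\zeta_0$. By \eqref{eq:pencil},
\[
S\circ(Q,\Pi_\kappa)=1+(\zeta-\zeta_0)S_1 ,
\]
where $S_1$ is compact on $\calH^2$. By the analytic Fredholm theorem,
\[
(1+(\zeta-\zeta_0)S_1)^{-1}S(0,f)
\]
is meromorphic on $\CC$. It equals $u(\zeta)$ for $|\zeta|\geq R_0$, apart from a discrete set. As it is bounded in $\calH$ near infinity, it is rational by Liouville's theorem. Its Laurent coefficients are the $T^jf$, by Theorem~\ref{Thm:Reduction}(2).
\end{proof}

\begin{Lemma}\label{Lem:finite}
Suppose that the Laplace sequence terminates, and let $f\in\calF_\kappa$. Then the sections $u_j=T^jf$ span a finite-dimensional space.
\end{Lemma}
\begin{proof}
Let the sequence terminate at step $m$, and assume that $f\neq0$. The zero set $Z$ of $\tau_mf^{m+1}$ is finite, by Lemma~\ref{Lem:zeros} and because $f$ is holomorphic. Moreover, $|\tau_mf^{m+1}|\geq c\operatorname{dist}(\cdot,Z)^p$ for some $c,p>0$.

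We claim that the open set $U$ on which $\tau_1,\dots,\tau_m$ have no zeros is dense. If not, take the least $k\leq m$ such that $\tau_k$ vanishes on an open set. Shrink that set so that $\tau_1,\dots,\tau_{k-1}$ have no zeros on it. By Theorem~\ref{Thm:Wronskian}(2), the $m+1$ sections $u_0,\dots,u_m$ satisfy there one monic equation of order $k\leq m$. So their Wronskian $\tau_mf^{m+1}$ vanishes on an open set, which is impossible.

Fix $j$. By Theorem~\ref{Thm:Wronskian}(1) and Cramer's rule, there are smooth functions $h_0,\dots,h_m$ on $\TT\smallsetminus Z$ such that
\begin{equation}\label{eq:cramer}
D^ku_j=\sum_{i=0}^mh_iD^ku_i,\qquad 0\leq k\leq m,
\end{equation}
and $h_i=O(\operatorname{dist}(\cdot,Z)^{-p})$. On $U\smallsetminus Z$, the relation \eqref{eq:cramer} also holds for $k=m+1$, by Theorem~\ref{Thm:Wronskian}(2). Applying $D$ to \eqref{eq:cramer} then gives $\sum_i(\dbar h_i)D^ku_i=0$ for $k\leq m$. Hence $\dbar h_i=0$ on $U\smallsetminus Z$, and by density on $\TT\smallsetminus Z$.

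Thus the $h_i$ are elliptic functions with poles in $Z$ of order at most $p$. Such functions form a finite-dimensional space that does not depend on $j$. Since $u_j=\sum_ih_iu_i$, the lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:Maximal}]
Suppose that $r=N$, and take a nonzero $f\in\calF_0$. By Lemma~\ref{Lem:rational}, the sections $u_0,\dots,u_n$ are linearly dependent for some $n$. By Theorem~\ref{Thm:Wronskian}(1), $\tau_nf^{n+1}=0$, so $\tau_n\equiv0$.

Moreover, $\Pi_\kappa$ is an isomorphism from $\calK$ to $\calF$ over the torus $\{y=R_0\}$. This torus is a deformation retract of $X$. Hence $\ch=1$.

Conversely, suppose that the sequence terminates, and fix $\kappa$. By Lemma~\ref{Lem:finite}, $\calF_\kappa$ lies in a finite-dimensional $T$-invariant space of smooth sections. So for large $|\zeta|$, all formal solutions converge, and $\dim\calK\geq N$. As $\kappa$ was arbitrary, this inequality holds on a set of positive measure in $\CC^2$. Therefore $r\geq N$, and $r=N$ by Theorem~\ref{Thm:Reduction}.
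\end{proof}

\section{The Growth of the Kernel}\label{Sec:Growth}

\begin{Theorem}\label{Thm:Growth}
If $1\leq r<N$, then $\ch=0$ and $r\leq N/2$.
\end{Theorem}

For a function $g(\kappa,\eta)$, let $\langle g\rangle_R$ be the average of $g(\eta+y,\eta)$ over $|y|=R$ and over $\eta$ in a fixed cell of $\Lambda^*$. With $\varphi$ as in \eqref{eq:phi}, put
\[
M(R):=\langle\varphi\rangle_R .
\]
Since $\varphi$ is invariant under deck transformations, we have
\begin{equation}\label{eq:means}
\begin{split}
\big\langle\log\|s(\kappa,\eta)\|^2\big\rangle_R&=M(R)+\ch\gamma R^2+O(1),\\
\big\langle\log\|s(\eta,\kappa)\|^2\big\rangle_R&=M(R)+O(1).
\end{split}
\end{equation}
Theorem~\ref{Thm:Growth} follows by comparing two estimates for $M$.

\begin{Lemma}\label{Lem:lower}
Let $r\geq1$. Then $M$ is finite and nondecreasing on $(0,\infty)$, and
\[
M(R)\geq\Big(\frac rN-\ch\Big)\gamma R^2-O(R)\quad\text{as }R\to\infty .
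\]
\end{Lemma}
\begin{proof}
The function $\log\|s\|^2$ is plurisubharmonic in $(\kappa,\bar\eta)$ and locally integrable. Let $\mu(y)$ be the average of $\varphi(\eta+y,\eta)$ over $\eta$, so that $M(R)$ is the circular mean of $\mu$. By invariance, $\mu(y)$ is also the average of $\varphi(\kappa,\kappa-y)$ over $\kappa$. The second description shows that $\mu$ is subharmonic, so $M$ is finite and nondecreasing.

The first description shows that $\mu(y)+\ch\gamma|y|^2$ is subharmonic. Its $\partial_y\partial_{\bar y}$-derivative is the average over $\eta$ of the positive measure $\partial_\kappa\partial_{\bar\kappa}\log\|s\|^2$. Since $r/b_0=\gamma r/N$, it suffices to prove that
\begin{equation}\label{eq:curvlower}
\partial_\kappa\partial_{\bar\kappa}\log\|s\|^2\geq\frac r{b_0}-\frac C{|y|}
\end{equation}
at the points with $|y|\geq R_0$ and $\dim\calK=r$.

Near such a point, $\calK$ is a holomorphic family of subspaces. Let $u$ be a holomorphic section with $\|u\|=1$ at the point, and define $\dot u$ as in \eqref{eq:curv}. Differentiating $Qu=0$ in $\kappa$ gives
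\[
Q\dot u+D_\eta^*\sigma u=0 .
\]
Put $f=\Pi_\kappa u$, and take the inner product with $v=G_\eta(\sigma^{-1}f)$. Since $D_\eta v=\sigma^{-1}f$, we obtain
\[
\langle\dot u,D_\kappa^*f\rangle+\langle\sigma W\dot u,v\rangle+\|f\|^2=0 .
\]
Here $\|D_\kappa^*f\|=\sqrt{b_0}\,\|f\|$ by \eqref{eq:ladder}, and $\|v\|\leq C|y|^{-1}\|f\|$ by Lemma~\ref{Lem:small}. Also $\|f\|\geq1-C|y|^{-1}$, by Theorem~\ref{Thm:Reduction}(1). Hence $\|\dot u\|^2\geq b_0^{-1}-C|y|^{-1}$. Summing over an orthonormal basis in \eqref{eq:curv} gives \eqref{eq:curvlower}.
\end{proof}

\begin{Lemma}\label{Lem:upper}
Let $1\leq r<N$. For every $K$ and almost every sufficiently large $R$,
\[
2M(R)\leq(1-\ch)\gamma R^2-K\log R .
\]
\end{Lemma}
\begin{proof}
Let $\ell=N-r\geq1$ be the generic rank of $\calR$. We express the product of the nonzero singular values of $\calR$ through a function $Z$ that is almost holomorphic, and then apply Jensen's formula to $Z$.

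Fix $\eta$ outside a null set. We may then assume that $s(\kappa,\eta)$ and $s(\eta,\kappa)$ are nonzero for all $\kappa$, and that $\calR$ has rank $\ell$ for generic $\kappa$. We work in the region $|y|>R_0$.

\smallskip
\emph{Definition of $Z$.} Locally, choose a holomorphic frame $g_1,\dots,g_N$ of $\calG(\kappa,\eta)$ with $g_1\wedge\dots\wedge g_r=s(\kappa,\eta)$. Put
\[
t=g_1\wedge\dots\wedge g_N,\qquad
e=\calR g_{r+1}\wedge\dots\wedge\calR g_N\in{\textstyle\bigwedge^\ell}\calF_\eta .
\]
Since $\calR$ annihilates $g_1,\dots,g_r$,
\begin{equation}\label{eq:wedge}
\big\|{\textstyle\bigwedge^\ell}\calR\big\|=\|e\|\,\|s(\kappa,\eta)\|\,/\,\|t\| .
\end{equation}

For $g\in\calG(\kappa,\eta)$ and $v\in\calK(\eta,\kappa)$, we have
\[
\langle\calR g,\Pi_\eta v\rangle=\langle Q(\kappa,\eta)g,v\rangle=\langle g,Q(\eta,\kappa)v\rangle=0 .
\]
So the range of $\calR$ is orthogonal to the $r$-plane represented by $\Pi_\eta s(\eta,\kappa)$. Here and below, projections act on exterior powers in the natural way. By Theorem~\ref{Thm:Reduction}(1), applied to $(\eta,\kappa)$, this $r$-vector has norm comparable to $\|s(\eta,\kappa)\|$.

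Let $\star:\bigwedge^r\calF_\eta\to\bigwedge^\ell\calF_\eta$ be the antilinear Hodge isometry, which sends a plane to its orthogonal complement. Then
\[
e=\delta\cdot\star\,\Pi_\eta s(\eta,\kappa)
\]
for a scalar function $\delta$. The vector $s(\eta,\kappa)$ is antiholomorphic in $\kappa$ and $\star$ is antilinear. Hence $\delta$ is holomorphic in $\kappa$.

Next, write $\Pi_\kappa t=\vartheta\,t_0(\kappa)$, where $\vartheta$ is smooth and nonvanishing. By \eqref{eq:dPi} and Theorem~\ref{Thm:Reduction}(1), we have
\[
\partial_{\bar\kappa}(\Pi_\kappa g_i)=(\partial_{\bar\kappa}\Pi_\kappa)g_i=P\,\Pi_\kappa g_i
\]
for an endomorphism $P$ of $\calF_\kappa$ with $\|P\|\leq C|y|^{-1}$. Therefore $\partial_{\bar\kappa}\vartheta=(\operatorname{tr}P)\vartheta$.

A change of frame multiplies $\delta$ and $\vartheta$ by the same determinant. So $Z:=\delta/\vartheta$ is a well-defined function on $|y|>R_0$. It is not identically zero, it is locally a holomorphic function times a smooth nonvanishing one, and
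\begin{equation}\label{eq:Z}
\partial_{\bar\kappa}Z=\chi Z,\qquad|\chi|\leq C|y|^{-1}.
\end{equation}
By \eqref{eq:t0} and \eqref{eq:wedge},
\begin{equation}\label{eq:logZ}
\begin{split}
\log|Z|^2={}&\log\big\|{\textstyle\bigwedge^\ell}\calR\big\|^2+\gamma|\kappa|^2\\
&-\log\|s(\kappa,\eta)\|^2-\log\|s(\eta,\kappa)\|^2+O(1),
\end{split}
\end{equation}
where the error is bounded uniformly in $\kappa$ and $\eta$.

\smallskip
\emph{Jensen's formula.} Let $j_\eta(R)$ be the mean of $\log|Z|^2$ over $|y|=R$. Let $n(R)$ be the winding number of $Z$ on this circle, which is defined for $R$ outside a discrete set. It is nondecreasing, because all zeros of $Z$ have positive index. In polar coordinates $y=Re^{i\theta}$,
\[
R\,\partial_R\log Z=-i\,\partial_\theta\log Z+2\bar y\chi .
\]
By \eqref{eq:Z}, it follows that $Rj_\eta'(R)=2n(R)+O(1)$. Hence, for $R_1>R_0$, $R_2=eR_1$ and $R\geq R_2$,
\begin{equation}\label{eq:jensen}
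j_\eta(R)\geq j_\eta(R_2)+\big(j_\eta(R_2)-j_\eta(R_1)-C\big)\log(R/R_2).
\end{equation}

We now average over $\eta$. By \eqref{eq:GQ}, $\calG$ and $\calR$ depend real analytically on $(\kappa,\eta)$. So $\|\bigwedge^\ell\calR\|^2$, taken in the Hilbert--Schmidt norm, is a nonzero real analytic function, and its logarithm is locally integrable. By \eqref{eq:logZ}, the same is true of $\log|Z|^2$. Thus $j_\eta(R)$ is integrable in $\eta$ for almost every $R$. Choose $R_1$ so that this holds at both $R_1$ and $R_2$. Then \eqref{eq:jensen} gives a constant $C_1$ such that
\[
\langle\log|Z|^2\rangle_R\geq-C_1\log R
\]
for almost every large $R$. On the other hand, by \eqref{eq:means} and \eqref{eq:logZ},
\[
\langle\log|Z|^2\rangle_R=\big\langle\log\|{\textstyle\bigwedge^\ell}\calR\|^2\big\rangle_R+(1-\ch)\gamma R^2-2M(R)+O(1).
\]
Since $\ell\geq1$, Theorem~\ref{Thm:Reduction}(3) shows that the first term on the right is less than $-(K+C_1+1)\log R$ for large $R$. This proves the lemma.
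\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:Growth}]
If $\ch\geq1$, then Lemma~\ref{Lem:upper} gives $M(R)\to-\infty$ along a sequence $R\to\infty$. This is impossible, because $M$ is nondecreasing. Hence $\ch\leq0$.

Comparing the coefficients of $R^2$ in Lemmas~\ref{Lem:lower} and \ref{Lem:upper}, we obtain $2(r/N-\ch)\leq1-\ch$, that is,
\[
\frac{2r}N\leq1+\ch .
\]
Since $r\geq1$, this forces $\ch>-1$. Therefore $\ch=0$ and $r\leq N/2$.
\end{proof}

\section{Proof of Theorem~\ref{Thm:Main}}\label{Sec:Result}

The last ingredient is a special case of the Diophantine relation of Dana, Avron and Zak \cite{DAZ}. We include a proof because the band need not be isolated.

\begin{Lemma}\label{Lem:Dioph}
If $r\geq1$ and $\ch=0$, then $q$ divides $r$.
\end{Lemma}
\begin{proof}
We use the coordinates $w$ of Section~\ref{Sec:Floquet}. The bundle $\det\calK$ is trivial, so it has a global generator $s(w)$ on $X$. The operator $U_1$ maps $\calK(w_1,w_2)$ bijectively onto $\calK(w_1,\omega w_2)$. Hence
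\[
U_1s(w_1,w_2)=g(w_1,w_2)\,s(w_1,\omega w_2)
\]
for a nonvanishing holomorphic function $g$ on $X$. Since $U_1^q$ acts on $\bigwedge^r\calK(w)$ as $w_1^r$, iteration gives
\[
w_1^r=\prod_{j=0}^{q-1}g(w_1,\omega^jw_2).
\]
All $q$ factors have the same winding number in $w_1$. So $q$ divides $r$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:Main}]
Suppose that the Laplace sequence terminates at step $m$. By Theorem~\ref{Thm:Maximal}, $r=N$ and $\ch=1$, so $\beta=\alpha$. Lemma~\ref{Lem:zeros} describes the zeros of $\tau_m$. Integrating \eqref{eq:PL} over $\CC/\Lambda$ gives
\[
\int_\Omega W\,dx=-\pi m\alpha-\pi\sum_i\nu_i ,
\]
where the sum runs over the zeros modulo $\Lambda$. By the definition of $W$, this is \eqref{eq:energy}.

Suppose now that the sequence does not terminate and that $r\geq1$. By Theorems~\ref{Thm:Reduction} and \ref{Thm:Maximal}, $r<N$. By Theorem~\ref{Thm:Growth}, $\ch=0$ and $\beta=r/q\leq\alpha/2$. By Lemma~\ref{Lem:Dioph}, $\beta$ is an integer.
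\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{Cor:Main}]
If $\alpha<2$, no integer $\beta$ satisfies $1\leq\beta\leq\alpha/2$. So every eigenvalue falls under Theorem~\ref{Thm:Main}(1). Since $H$ has no singular continuous spectrum, this proves (1).

Under either hypothesis of (2), we have $r=N$. Fix $x\in\TT$, and use \eqref{eq:basepoint} to choose $f\in\calF_\kappa$ with $f(x)\neq0$. By Lemma~\ref{Lem:rational}, we can clear denominators in the formal solution. This gives a finite sum $\sum_{j=0}^dv_j\zeta^{-j}$ of smooth sections, with $v_0=f$ and $d\geq1$, that solves $(D'+\zeta)Dv=Wv$. Put $v_{d+1}=0$ and compare coefficients. Near $x$ we find $W=f^{-1}Dv_1$ and
\[
D'Dv_j+Dv_{j+1}=f^{-1}(Dv_1)\,v_j,\qquad1\leq j\leq d .
\]
Since $B$ is real analytic, so is $\sigma$. In a real analytic local gauge, $f$ and the coefficients of $D$ and $D'$ are then real analytic. Thus $v_1,\dots,v_d$ solve a semilinear elliptic system with real analytic coefficients, whose principal part is the Laplacian. Smooth solutions of such a system are real analytic \cite{Mo}. Hence $W$ is real analytic near $x$, and so is $V$.
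\end{proof}

\end{document}
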